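\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\II}{\mathbb I}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\OO}{\mathcal O}
\newcommand{\X}{\mathfrak X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\db}{\bar\partial}
\newcommand{\dz}[1]{\partial_{\bar z_{#1}}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\im}{im}

\begin{document}

\title{The complex Frobenius theorem without constant rank}
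\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study elliptic involutive modules of smooth complex vector fields whose rank may vary. Our main result is that every locally finitely generated module of this kind is generated, in suitable smooth coordinates, by real translations, the Cauchy--Riemann operators and holomorphic vector fields. We also show that finitely presented modules with a flat $\db$-connection are coherent analytic sheaves, and we obtain a Newlander--Nirenberg theorem for singular spaces.
\end{abstract}

\maketitle

\section{Introduction}

Involutive systems of complex vector fields give a common language to foliations, complex manifolds and overdetermined equations. Those produced by geometry, such as the images of anchor maps, often have jumping rank. This paper determines their local structure when they are \emph{elliptic}, meaning that the system and its conjugate together span all directions.

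The Frobenius theorem has two classical extensions. For real vector fields, Hermann \cite{He} replaced constant rank by finite generation, which led to the modern notion of singular foliation \cite{AS}. For complex vector fields, Nirenberg \cite{Ni} deduced from the Newlander--Nirenberg theorem \cite{NN} that an elliptic involutive \emph{subbundle} is spanned by $\partial_t$ and $\partial_{\bar z}$ in suitable coordinates $(t,z)$; see \cite{HT,St,Ya} for refinements concerning regularity.

Smooth complex systems of varying rank have been understood in the presence of extra structure. Bailey \cite{Ba} proved that generalized complex manifolds are locally products of symplectic and holomorphic Poisson manifolds, a result which underlies their integration \cite{BG}. On the linear side, Pali \cite{Pa} extended the Koszul--Malgrange theorem \cite{KM} to modules with a finite free resolution; a related theorem of Weinkove \cite{Wk} also uses finite generation of relations. Real-analytic systems can be handled by complexification, but analyticity has to be established case by case (see \cite{We}).

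To our knowledge, it has remained open whether finite generation alone suffices, as it does in Hermann's theorem. The difficulty is that the sheaf of smooth functions is not coherent: finitely many vector fields may satisfy infinitely many independent relations, and formal relations need not come from smooth ones. We prove that ellipticity rules this out.

\medskip
\noindent{\bf Main results.}
Let $\E$ and $\X$ be the sheaves of smooth complex-valued functions and complex vector fields on a manifold $M$.

\begin{theorem}\label{thm:main}
Let $\F\subset\X$ be a locally finitely generated $\E$-submodule such that
\[
[\F,\F]\subset\F,\qquad \F+\overline{\F}=\X .
\]
Then each point of $M$ is the origin of smooth coordinates $(t,z)\in\R^s\times\C^n$ in which $\F$ is generated by
\[
\partial_{t_1},\dots,\partial_{t_s},\qquad \dz1,\dots,\dz n,
\]
and finitely many holomorphic vector fields $\sum_j b_j(z)\partial_{z_j}$ vanishing at $z=0$.
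\end{theorem}

Nothing is assumed about the relations among the generators or about the set where the rank drops, and $\F$ is not assumed to come from a Lie algebroid. The proof uses the following linear counterpart, which removes the resolution hypothesis from Pali's theorem.

\begin{theorem}\label{thm:lin}
Let $P$ be a locally finitely presented $\E$-module on a complex manifold, equipped with a flat $\db$-connection $\nabla$. Then $\ker\nabla$ is a coherent $\OO$-module and $P=\E\otimes_\OO\ker\nabla$.
\end{theorem}

We borrow a viewpoint from Bursztyn and Drummond \cite{BD}. They regard a tensor as a componentwise linear function on a larger space, solve an integration problem for functions there, and recover a tensor because homogeneity is preserved. Here a module of vector fields along a subvariety is regarded as a homogeneous ideal of functions on a vector bundle. Smoothness of the subvariety and constancy of the rank then merge into smoothness of a single ideal. We make that ideal convergent by an iteration which preserves homogeneity, and read off the module in degree one. Unique continuation removes the remaining flat errors, and a Noetherian induction over invariant ideals completes the argument.

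Two further methods come from earlier work. The convergence step adapts Elkik's algebraization technique \cite{El}, and the passage from a finite resolution to a normal form adapts Malgrange's proof of the Newlander--Nirenberg theorem \cite{Ma2}.

Section~\ref{sec:prelim} collects the algebraic tools. Section~\ref{sec:ell} contains examples and consequences, including an integrability theorem for singular subspaces of almost complex manifolds. Both theorems are proved in Section~\ref{sec:proofs}. The appendix treats structures with a finite resolution.

\section{Preliminaries}\label{sec:prelim}

We work near $0\in\C^n$. Modules are sheaves on a neighbourhood of $0$, which may be shrunk finitely many times. \emph{When a statement is made for all integers $k$, the neighbourhood does not depend on $k$.} Complex coordinates are smooth complex functions whose real and imaginary parts form a chart. The sheaf $\OO$, and the span $\X'$ of the $\partial_{z_j}$, refer to the coordinates in use.

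\subsection{Smooth and holomorphic modules}

Put $\wh\E=\C[[z,\bar z]]$. For $N\subset\E^p$ and $P=\E^p/N$, let $\wh N$ be the module of Taylor series at $0$ of elements of $N$, and let $\wh P=\wh\E^p/\wh N$. We call $N$ \emph{holomorphic} if $N=\E N_0$ with $N_0\subset\OO^p$ coherent. A \emph{finite resolution} is a resolution of finite length by free modules of finite rank. We use two theorems of Malgrange \cite[Ch.~VI]{Ma1}.
\begin{itemize}
\item[(M1)] $\E$ is faithfully flat over the real-analytic functions, hence over $\OO$.
\item[(M2)] If $N$ is holomorphic, a section of $\E^p$ which belongs to $N$ formally at every point is a section of $N$.
\end{itemize}
Let $P_0$ be coherent. By (M1), $\E\otimes P_0$ has a finite resolution which stays exact on Taylor series, and its Dolbeault complex is a fine resolution of $P_0$. Flatness and Nakayama's lemma also give:
\begin{itemize}
\item[(M3)] If $N'\subset N$, $N$ is holomorphic and $\wh N'=\wh N$, then $N'=N$ near $0$.
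\end{itemize}
We will often use the following standard fact.
\begin{itemize}
\item[(M4)] Let $0\to P'\to P\to P''\to0$ be exact, where $P''$ has a finite resolution. If $P$ is finitely presented, so is $P'$. If $P'$ has a finite resolution, so does $P$.
\end{itemize}

A vector field $X$ \emph{acts} on $P$ if there is a $\C$-linear operator $\nabla_X$ with $\nabla_X(fu)=f\nabla_Xu+X(f)u$. A flat $\db$-connection is an action of $\dz1,\dots,\dz n$ by commuting operators. We call it \emph{$\db$-coherent} if the conclusion of Theorem~\ref{thm:lin} holds.

\begin{theorem}[Pali \cite{Pa}]\label{thm:pali}
A module with a flat $\db$-connection which locally has a finite resolution is $\db$-coherent.
\end{theorem}

If $N\subset\E^p$ is preserved by the $\dz j$ and $\E^p/N$ is $\db$-coherent, then $N$ is holomorphic: by (M1), it is generated by the kernel of $\OO^p\to\ker\nabla$.

\subsection{Completion along an analytic set}\label{sub:compl}

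Let $\fa=(a_1,a_2,\dots)\subset\OO$ be a nonzero coherent ideal whose zero set $\Sigma$ contains $0$, and put $\delta=\sum|a_i|^2$. In this setting a function is called \emph{flat} if it vanishes to infinite order along $\Sigma$. By the {\L}ojasiewicz inequality, a flat function divided by $\delta$ is flat. So the flat functions are those lying in $\fa^k\E$ for all $k$.

\emph{Borel summation} holds in the following form: given $g_k\in\fa^k\E$ on a fixed open set, there is a smooth $g$ with $g-\sum_{j<k}g_j\in\fa^k\E$ for all $k$. Indeed, multiply $g_k$ by a cutoff equal to $1$ near $\Sigma$, chosen so that the product has $C^{k-1}$-norm at most $2^{-k}$ on the $k$-th set of a compact exhaustion. The resulting series converges, and its tails lie in the required ideals by (M2).

For a closed polydisc $K$ centred at $0$, the ring $\OO(K)$ is Noetherian \cite{Fr}, and its finitely generated modules correspond to coherent sheaves near $K$ by Cartan's Theorems A and B. Let $R=R(K)$ be its $\fa$-adic completion. The maps $R(K)\to R(K')$, for $K'\subset K$, and $R\to\C[[z]]$ are flat. By Borel summation, elements of $R$ are represented by smooth functions on the interior of $K$, uniquely up to flat ones.

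Suppose that $N\subset\E^p$ is finitely generated and that
\begin{equation}\label{eq:formalhol}
N+\fa^k\E^p=\E N_k\quad\text{for all $k$, with $N_k\subset\OO^p$ coherent.}
\end{equation}
The $N_k(K)$ determine a submodule $N_\infty\subset R^p$ which agrees with $N_k(K)$ modulo $\fa^k$. By Krull's intersection theorem, $N_\infty$ generates $\wh N$ over $\wh\E$.

\begin{lemma}\label{lem:closure}
Assume \eqref{eq:formalhol}. If $g\in N+\fa^k\E^p$ for all $k$, then near $0$ it is the sum of a section of $N$ and a flat section.
\end{lemma}

\begin{proof}
By the Artin--Rees lemma, there is a $\kappa$ with $N_\infty\cap\fa^{k+\kappa}R^p\subset\fa^kN_\infty$ for all $k$. Reducing modulo $\fa^{k+\kappa+1}$ and using (M1), we get
\[
(N+\fa^{k+\kappa+1}\E^p)\cap\fa^{k+\kappa}\E^p\subset\fa^kN+\fa^{k+\kappa+1}\E^p
\]
on the interior of $K$. We can therefore choose $u_k\in\fa^kN$ successively so that $g-u_0-\dots-u_k\in\fa^{k+\kappa+1}\E^p$. Apply Borel summation to the coefficients of the $u_k$ with respect to generators of $N$.
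\end{proof}

\subsection{Fitting and Jacobian ideals}

If $P$ is the cokernel of a matrix $W$ with $p$ rows, its Fitting ideal $\Phi_e=\Phi_e(P)$ is generated by the minors of $W$ of size $p-e$; thus $\Phi_{-1}=0$. For $I=(w_1,\dots,w_r)$, let $J_c=J_c(I)$ be generated by $I$ and the minors of size $c$ of the Jacobian matrix of $w$; thus $J_0=\E$. These ideals do not depend on the choices made.

\begin{lemma}\label{lem:fitting}
If $X$ acts on $P$, it preserves each $\Phi_e(P)$. If $X$ preserves $I$, it preserves each $J_c(I)$.
\end{lemma}

\begin{proof}
Lifting $\nabla_X$ to the presentation gives $X(W)=AW+WB$ for some matrices $A,B$, which proves the first claim. Modulo $I$, the $J_c$ are the Fitting ideals of $\Omega^1/(I\Omega^1+\E\,dI)$, and $X$ acts on this module by Lie derivative.
\end{proof}

\begin{definition}
Let $I$ be finitely generated and let $P$ be finitely presented, with $IP=0$. An ideal $\fb$ is \emph{adapted} to $(I,P)$ if, for some $c$ and $e$, the inclusions
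\begin{equation}\label{eq:adapted}
J_{c+1}\subset I,\qquad \fb\subset J_c,\qquad \fb\,\Phi_{e-1}\subset I,\qquad \fb\subset I+\Phi_e
\end{equation}
hold for the Taylor series at $0$.
\end{definition}

\subsection{Modules as fibrewise linear functions}

Let $\Lambda$ be one of our rings of functions. As in \cite{BD}, we identify $u\in\Lambda^p$ with the function $\ell_u=\sum u_i\lambda_i$ on the dual bundle. For vector fields, this is the cotangent bundle. An ideal $I\subset\Lambda$ and a module $I\Lambda^p\subset N\subset\Lambda^p$ are then the parts of degree $0$ and $1$ of the homogeneous ideal
\[
\II(I,N)=(I,\ \ell_u:u\in N)\subset\Lambda[\lambda_1,\dots,\lambda_p].
\]
The inclusions \eqref{eq:adapted} make this ideal smooth away from $\fb$.

\begin{lemma}\label{lem:smooth}
Let $\Lambda=\C[[z]]$, and suppose that $I$, $P=\Lambda^p/N$ and $\fb$ satisfy \eqref{eq:adapted}. After localization at a prime $\mathfrak p\supset I$ not containing $\fb$, the ideal $I$ is generated by $c$ elements with independent differentials, and $P$ is free of rank $e$ over $\Lambda/I$. Hence $\II(I,N)$ is generated by $c+p-e$ elements with independent differentials. The same holds for coherent analytic sheaves satisfying \eqref{eq:adapted}, at zeros of $I$ where $\fb$ does not vanish.
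\end{lemma}

\begin{proof}
Choose $w_1,\dots,w_c\in I$ with an invertible Jacobian minor. The derivations annihilating them have a basis $D_{c+1},\dots,D_n$ such that each $D_jg$ is, up to a unit, a Jacobian minor of $(w_1,\dots,w_c,g)$. Since $J_{c+1}\subset I$, the $D_j$ preserve the image of $I$ in the regular local ring $\Lambda_{\mathfrak p}/(w_1,\dots,w_c)$. By the Jacobian criterion in characteristic zero, an element of this ring of order $m>0$ has a derivative of order $m-1$. So a proper ideal preserved by the $D_j$ is zero, and $I_{\mathfrak p}=(w_1,\dots,w_c)$.

Modulo $I_{\mathfrak p}$ we have $\Phi_{e-1}=0$ and $\Phi_e=(1)$, so $P_{\mathfrak p}$ is free of rank $e$. Thus $\II(I,N)$ is generated by $w_1,\dots,w_c$ and $p-e$ independent linear forms, whose Jacobian matrix is block triangular. The analytic case has the same proof.
\end{proof}

\section{Singular elliptic structures}\label{sec:ell}

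\subsection{Definition and examples}

\begin{definition}
A \emph{singular elliptic structure} is a module $\F\subset\X$ satisfying the hypotheses of Theorem~\ref{thm:main}. An ideal is \emph{invariant} if $\F$ preserves it. A point $x$ is of \emph{complex type} if the space of values $\F(x)$ contains no nonzero real vector.
\end{definition}

\begin{example}
A holomorphic singular foliation and the $(0,1)$-vector fields together generate a singular elliptic structure. The image of any elliptic anchor which preserves brackets is another example, whether or not the bracket satisfies the Jacobi identity. If $\F$ is a singular elliptic structure and $I$ is a finitely generated invariant ideal, then $\F+I\X$ is again one.
\end{example}

\begin{example}
Finite generation is needed even to find the operators $\dz j$ in $\F$. Hill \cite{Hi} gave an almost complex structure which is integrable on a closed half-space but has no holomorphic coordinates smooth up to the boundary. If $I$ is the ideal of functions vanishing on the half-space, then $\Gamma(T^{0,1})+I\X$ is involutive and elliptic, and it contains no such system of operators near the boundary point in question.
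\end{example}

\subsection{Points of complex type}\label{sub:type}

We recall the usual splitting argument (see \cite{AS}), valid for smooth, convergent or formal coefficients. Suppose that a finitely generated involutive module contains a coordinate field $\partial_y$. The other generators $Y$ may be chosen to annihilate $y$, and then $[\partial_y,Y]=AY$ for a matrix $A$. Multiplying $Y$ by the inverse of a fundamental solution of this linear equation makes it independent of $y$.

Suppose that $X\in\F$ has a nonzero real value at $0$. By ellipticity there is $Y\in\F$ with $Y(0)=0$ and the same imaginary part as $X$. We can straighten the real field $X-Y$ and split it off. Repeating this reduces Theorem~\ref{thm:main} to points of complex type. For the rest of this subsection, $0$ is such a point.

\begin{lemma}\label{lem:formal}
The normal form of Theorem~\ref{thm:main} holds for $\wh\F$. It holds for $\F$ if $\F$ has real-analytic generators in some chart.
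\end{lemma}

\begin{proof}
In the analytic case the structure functions can be chosen analytic, by (M1). In either case, apply the splitting argument $n$ times in complexified variables. This gives coordinates $(y,z)$ in which the generators are the $\partial_{y_j}$ and fields in $z$ alone that vanish at $0$. The $dz_j$ span the annihilator of $\F(0)$, so $(z,\bar z)$ are also coordinates. Both the $\partial_{y_j}$ and the $\dz j$ span the annihilator of the $dz_j$.
\end{proof}

Realize these formal coordinates by smooth ones, and put $\fm=(z_1,\dots,z_n)\subset\E$. This ideal contains every function with zero Taylor series at $0$, so $\E/\fm=\C[[\bar z]]$. It is invariant. It contains every proper invariant ideal, since all $\bar z$-derivatives of an element of such an ideal vanish at $0$.

\begin{lemma}\label{lem:next}
Let $I\subset\fm$ be a finitely generated invariant ideal. Let $P$ be a finitely presented module with $IP=0$ on which every element of $\F$ acts.
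\begin{itemize}
\item[(a)] If $I=\fm$, then $P$ is free over $\E/\fm$; in particular $P\cong\E\otimes P_0$ with $P_0$ coherent.
\item[(b)] Otherwise there is a finitely generated invariant ideal $I\subset I'\subset\fm$, adapted to $(I,P)$, with $\wh I'\ne\wh I$.
\end{itemize}
\end{lemma}

\begin{proof}
In (a), Lemma~\ref{lem:fitting} shows that each Fitting ideal of $P$ over $\E/\fm$ is $0$ or $(1)$. For (b), let $c$ be largest with $\wh J_c\neq\wh I$, and let $e$ be smallest with $\wh J_c\wh\Phi_e\not\subset\wh I$. The ideal $I+J_c\Phi_e$ is invariant and adapted. Take it as $I'$ if it is proper. Otherwise take $I'=\fm$, noting that $\wh I\neq\wh\fm$ by (M3).
\end{proof}

\subsection{Consequences of the main results}

By Theorem~\ref{thm:main}, each set $\{x:\dim\F(x)\le r\}$ is locally the product of $\R^s$ with a complex analytic set. Invariant modules of tensors become holomorphic in the same coordinates.

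\begin{corollary}\label{cor:tensors}
Let $N$ be a locally finitely generated module of complex $(q,p)$-tensor fields, preserved by the Lie derivatives along $\F$. In the coordinates of Theorem~\ref{thm:main}, $N$ is locally generated by tensors whose components are holomorphic functions of $z$ alone.
\end{corollary}

\begin{proof}
The fields $\partial_{t_i}$ and $\dz j$ act componentwise. The splitting argument makes the generators independent of $t$, and Theorem~\ref{thm:lin} then applies to the quotient by $N$.
\end{proof}

The next result is the Newlander--Nirenberg theorem when $I=0$.

\begin{corollary}
Let $(M,J)$ be an almost complex manifold. Let $I\subset\E$ be a locally finitely generated ideal which is preserved by the $(0,1)$-vector fields and contains the components of the Nijenhuis tensor. Then the zero set of $I$, with the sheaf of sections of $\E/I$ annihilated by $\db_J$, is a complex analytic space.
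\end{corollary}

\begin{proof}
The module $\Gamma(T^{0,1})+I\X$ is a singular elliptic structure, and the zeros of $I$ are of complex type. In the coordinates of Theorem~\ref{thm:main} we have $I=\E I_0$, by Corollary~\ref{cor:tensors}. The $\dz j$ form a frame of $T^{0,1}$ modulo $I\X$, so the sheaf in question is $\OO/I_0$.
\end{proof}

\section{Proof of the theorems}\label{sec:proofs}

We first outline the argument. By Theorem~\ref{thm:pali} and Proposition~\ref{prop:res}, it suffices to construct finite resolutions. Given $(I,P)$, Lemma~\ref{lem:next} provides a larger ideal, whose zero set $\Sigma$ will be analytic by induction. We make all the data holomorphic to infinite order along $\Sigma$, and then show that their formal regularity away from $\Sigma$ forces them to be isomorphic to holomorphic data. This last step is common to both theorems, so we begin with it.

\subsection{Straightening ideals and modules}

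Let $\fa$, $\Sigma$ and $\delta$ be as in Section~\ref{sub:compl}, and consider vector fields
\begin{equation}\label{eq:Z}
Z_j=\dz j+\mu_j,\qquad \mu_j\in\X'\ \text{ flat along }\Sigma,\qquad j=1,\dots,n.
\end{equation}
An action of the $Z_j$ on $P$ induces an action of the $\dz j$ on $P/\fa^kP$. We say that $P$ is \emph{holomorphic along $\Sigma$} if, for all $k$, this is a flat and $\db$-coherent connection.

\begin{proposition}\label{prop:straight}
Let $I$ be a finitely generated ideal preserved by the $Z_j$, and let $P$ be a finitely presented module with $IP=0$ on which the $Z_j$ act. Suppose that $\E/I$ and $P$ are holomorphic along $\Sigma$, and that $\fa\E$ is adapted to $(I,P)$. Then there are complex coordinates in which $I$ is holomorphic and $P\cong\E\otimes P_0$ with $P_0$ coherent.
\end{proposition}

The isomorphism is one of $\E$-modules; it is not claimed to respect the actions.

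\begin{proof}
\noindent{\bf Step 1: a presentation.}
Write $P/\fa^kP=\E\otimes P_k$. By (M1), $P_{k+1}/\fa^kP_{k+1}=P_k$. Choose generators of $P_1$ on a polydisc and lift them successively to the $P_k$, using Cartan's Theorem B. Borel summation gives sections of $P$ inducing all these lifts, and they generate $P$ near $0$. So $P=\E^p/N$, where $N\supset I\E^p$ is finitely generated and satisfies \eqref{eq:formalhol}. The ideal $I$ also satisfies \eqref{eq:formalhol}.

\smallskip
\noindent{\bf Step 2: a convergent model.}
Let $f=(f_1,\dots,f_r)$ be a column of generators of $\II(I_\infty,N_\infty)\subset R[\lambda]$, homogeneous of degree $0$ or $1$. Let $S$ be a matrix whose $q$ rows are homogeneous generators of the relations among the $f_i$. Over $B=R[\lambda]/(f)$ we have a complex
\[
B^{n+p}\xrightarrow{\ \partial f\ }B^r\xrightarrow{\ S\ }B^q,
\]
where $\partial f$ is the Jacobian matrix in $(z,\lambda)$ and $\ker S=\mathrm{Hom}((f),B)$. It is exact wherever $(f)$ is generated by elements with independent differentials. By Lemma~\ref{lem:smooth}, a power of $\fa$ kills its homology after tensoring with $\C[[z]]$. The homology is finitely generated, so it is killed by $u\fa^b$ for some $b$ and some $u\in R$ with $u(0)\ne0$. We shrink $K$ so that $u$ is a unit.

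The Artin--Rees lemma now gives $\kappa\ge1$ such that, for all $m\ge\kappa$,
\begin{gather}
\im S\cap\fa^{m+\kappa+1}B^q\subset S(\fa^{m+1}B^r),\qquad
\ker S\cap\fa^mB^r\subset\partial f(\fa^{m-\kappa}B^{n+p}),\label{eq:AR1}\\
(f)\cap\fa^{\kappa}R[\lambda]\subset\fa\cdot(f).\label{eq:AR2}
\end{gather}
By flatness, these inclusions persist, with the same $\kappa$, when $K$ is shrunk further.

Write each coefficient of $f$ and $S$ as a convergent function plus a combination of fixed generators of $\fa^{2\kappa+1}$. Regard the coefficients of these combinations as unknowns in the equation $Sf=0$. This is a polynomial system over $\C\{z\}$ with a solution in $\C[[z]]$, so it has a convergent solution by Artin's theorem \cite{Ar}. After shrinking $K$ we obtain convergent $f_0,S_0$, homogeneous of the same degrees as $f,S$, with
\[
S_0f_0=0,\qquad (f_0,S_0)\equiv(f,S)\mod\fa^{2\kappa+1}.
\]

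Consider substitutions $\sigma(z,\lambda)=(z+\xi,\lambda+\eta\lambda)$, where $\xi$ and $\eta$ have entries in $\fa^{\kappa+1}R$. They act on convergent functions by Taylor's formula. Suppose that the class $h$ of $f_0\circ\sigma$ lies in $\fa^mB^r$, with $m\geq 2\kappa+1$; this holds for $\sigma=\mathrm{id}$ and $m=2\kappa+1$. Since $(S_0\circ\sigma)h=0$, we have $Sh\in\fa^{m+\kappa+1}B^q$. By \eqref{eq:AR1},
\[
h\equiv\partial f\cdot v\mod\fa^{m+1}B^r,\qquad v\in\fa^{m-\kappa}R[\lambda]^{n+p}.
\]
Taking homogeneous parts, we may assume that the $z$-components of $v$ have degree $0$ and its $\lambda$-components have degree $1$. Then $\sigma-v$ is a substitution of the same kind. As $(\partial f_0)\circ\sigma\equiv\partial f$ and $v\equiv0$ modulo $\fa^{\kappa+1}$, the class of $f_0\circ(\sigma-v)$ lies in $\fa^{m+1}B^r$.

The iteration converges to a substitution $\sigma$ such that $f_0\circ\sigma$ has entries in $(f)$ and is congruent to $f$ modulo $\fa^{\kappa+1}$. By \eqref{eq:AR2} and Nakayama's lemma in degrees $0$ and $1$, these entries generate $(f)$.

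Represent $\xi$ and $\eta$ by smooth functions, and use $\sigma$ as a change of coordinates and of frame. The ideal $\fa\E$ is unchanged, because $\xi\in\fa^2\E$. Since $\db\xi$ is flat, suitable combinations of the $Z_j$ again have the form \eqref{eq:Z}. Let $I_0$ and $N_0$ be the parts of degree $0$ and $1$ of $(f_0)$. Now $I$ and $N$ agree with $\E I_0$ and $\E N_0$ modulo $\fa^k$, for all $k$. In particular their Taylor series agree, so $I_0$, $\OO^p/N_0$ and $\fa$ satisfy \eqref{eq:adapted} as analytic sheaves near $0$.

Apply Lemma~\ref{lem:closure} to $N$ and to $\E N_0$. It shows that $N$ is generated by flat perturbations of generators of $N_0$, together with finitely many flat sections. Allowing zero columns, we can therefore write
\[
N=\im W,\qquad N_0=\im W_0,\qquad W-W_0\ \text{ flat}.
\]
The same applies to $I$. It also applies to $I^+=I+\fa\,\Phi_{e-1}(P)$, because $\fa\,\Phi_{e-1}(\OO^p/N_0)\subset I_0$. So there are columns $w,w_0$ with
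\[
I^+=(w),\qquad I_0=(w_0),\qquad w-w_0\ \text{ flat}.
\]
By Lemma~\ref{lem:fitting}, the $Z_j$ preserve $I^+$.

\smallskip
\noindent{\bf Step 3: a flat change of coordinates.}
Let $V$ be the zero set of $I_0$. By Lemma~\ref{lem:smooth}, $V\setminus\Sigma$ is a submanifold of codimension $c$, possibly empty, with ideal $I_0$. Call a function on an open set disjoint from $\Sigma$ \emph{moderate} if each of its derivatives is $O(\delta^{-b})$ for some $b$, and \emph{negligible} if each is $O(\delta^b)$ for all $b$.

On the tube $T=\{|w_0|^2<\delta^3\}$, the inclusions \eqref{eq:adapted} give
\[
|{\wedge^c}\partial w_0|^2\ge\delta/C,\qquad |{\wedge^{c+1}}\partial w_0|^2\le C\delta^3
\]
near $0$. So $\partial w_0\,\partial w_0^*$ has $c$ eigenvalues at least $\delta/C'$, and the others are at most $C'\delta^2$. Let $\Pi$ be the spectral projection for the first group, and put
\[
G=\partial w_0^*\,(\partial w_0\,\partial w_0^*+1-\Pi)^{-1}\Pi,\qquad\text{so that}\quad \partial w_0\,G=\Pi.
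\]
By the resolvent formula, $\Pi$ and $G$ are moderate on $T$, and $|G|=O(\delta^{-1/2})$. For $x\in T$ near $0$, the map
\[
v\longmapsto-\Pi(x)\big[\,w(x+G(x)v)-w_0(x)-\partial w_0(x)G(x)v\,\big]
\]
has negligible value at $v=0$, and its derivative is $O(\delta)$ on the ball $|v|\le\delta^2$. It thus has a unique fixed point $v(x)$ in that ball, and implicit differentiation shows that $v$ is negligible. Since $v=\Pi v$, we get $\Pi[w(x+Gv)-w_0(x)]=0$.

Let $\chi$ be a cutoff equal to $1$ near $0$ and supported in $(-1,1)$. The map $x\mapsto x+\chi(|w_0|^2/\delta^3)Gv$ extends to a local diffeomorphism which differs from the identity by a flat map. Pull back $w$, $W$, $I$ and the $Z_j$ by it, and restore the form \eqref{eq:Z}. The conclusions of Step 2 still hold, and in addition
\begin{equation}\label{eq:gauge}
\Pi w=\Pi w_0\quad\text{in a neighbourhood of }V\setminus\Sigma.
\end{equation}

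\smallskip
\noindent{\bf Step 4: unique continuation.}
We claim that $w$ vanishes on $V\setminus\Sigma$ near $0$. Take a resolution of singularities \cite{BM} of the closure of the graph of the Grassmannian-valued map $x\mapsto\im\partial w_0(x)$ on $V\setminus\Sigma$. This gives a complex manifold $\widetilde V$ and a proper holomorphic map $\pi:\widetilde V\to V$ which identifies a dense open set with $V\setminus\Sigma$. Moreover $\Pi\circ\pi$ extends smoothly to $\widetilde V$. The function $h=w\circ\pi$ is flat along $\pi^{-1}(\Sigma)$, and $\Pi h=0$ by \eqref{eq:gauge}.

Let $u_i$ be holomorphic coordinates near a point of $\pi^{-1}(0)$. By \eqref{eq:Z},
\[
d\pi(\partial_{\bar u_i})=X_i-m_i,
\]
where $X_i$ is a combination of the $Z_j$ with bounded coefficients and $m_i$ is a flat vector of type $(1,0)$. Off $\pi^{-1}(\Sigma)$, put $v_i=\partial w_0(m_i)\in\im\Pi$. Then $m_i-Gv_i$ is tangent to $V$, so it equals $d\pi(\tau_i)$ for a $(1,0)$-vector field $\tau_i$. By the {\L}ojasiewicz inequality $d\pi$ has a moderate left inverse, so $\tau_i$ extends to a flat vector field.

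Set $\widetilde Z_i=\partial_{\bar u_i}+\tau_i$. Then $d\pi(\widetilde Z_i)=X_i-Gv_i$, and hence
\begin{equation}\label{eq:uc}
\widetilde Z_ih=X_iw-v_i-\varepsilon v_i,\qquad \varepsilon=\partial(w-w_0)\,G\ \text{ negligible}.
\end{equation}
Here $X_iw=O(|h|)$, because the $Z_j$ preserve $I^+$. Also $\Pi\widetilde Z_ih=-(\widetilde Z_i\Pi)h=O(|h|)$. Applying $\Pi$ to \eqref{eq:uc} gives $v_i=O(|h|)$. Therefore
\[
|\widetilde Z_ih|\le C|h|,
\]
and by density this holds across $\pi^{-1}(\Sigma)$.

The $\widetilde Z_i$ span the $(0,1)$-bundle of a smooth almost complex structure. Every point close to the given one is joined to it by a small pseudoholomorphic disc \cite[\S1]{IR}. On such a disc $|\db h|\le C|h|$ and $h$ has a zero of infinite order, so $h=0$ by the Carleman similarity principle \cite[\S2.3]{MS}. Thus $h$ vanishes near $\pi^{-1}(0)$, and the claim follows since $\pi$ is proper.

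\smallskip
\noindent{\bf Step 5: the ideal.}
Near a point of $V\setminus\Sigma$, let $y_1,\dots,y_c$ be independent generators of $I_0$. Then $w_0=Ay$, where $A$ is injective with image $\im\Pi$ at that point. So the entries of $\Pi w_0$ generate $(y)$. By \eqref{eq:gauge} and Step 4,
\[
(y)\subset I^+\subset(y)+(\bar y).
\]
In particular $Z_jy_i=0$ on $V$. As the $Z_j$ and their conjugates form a frame, the matrix $(Z_j\bar y_i)$ has rank $c$ there.

Suppose that $I^+\subset(y)+(\bar y)^m$ with $m\ge1$, and let $g=\sum b_iy_i+\sum_{|\alpha|=m}g_\alpha\bar y^\alpha$ belong to $I^+$. Since $Z_jg$ and $Z_jy_i$ lie in $I^+$, we find $\sum g_\alpha Z_j(\bar y^\alpha)\in(y)+(\bar y)^m$. So at each point of $V$ all partial derivatives of the polynomial $\sum g_\alpha\bar y^\alpha$ vanish, and $g_\alpha|_V=0$. Hence $I^+\subset(y)+(\bar y)^{m+1}$.

It follows that $w$ belongs formally to $\E I_0$ at each point of $V\setminus\Sigma$. This is also true on $\Sigma$, where $w-w_0$ is flat, and it is trivial outside $V$. By (M2), $I\subset I^+\subset\E I_0$. By (M3), the three ideals are equal.

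\smallskip
\noindent{\bf Step 6: the module.}
By \eqref{eq:adapted}, the stalk of $\OO^p/N_0$ at $0$ becomes projective over $\OO/I_0$ once a generator $a_i$ of $\fa$ is inverted. So there are holomorphic matrices $H_i$ and an integer $b$ with $W_0H_iW_0\equiv a_i^bW_0$ modulo $I_0$. Put
\[
H=\frac{\sum\bar a_i^{\,b}H_i}{\sum|a_i|^{2b}},\qquad g=1+(W-W_0)H.
\]
The matrix $g-1$ is smooth and flat, and $gW_0\equiv WHW_0$ modulo $I$ outside $\Sigma$.

At a point of $V\setminus\Sigma$, work over $\E/I$. The image of $gW_0$ is a free direct summand of rank $p-e$ contained in the image of $W$. The minors of $W$ of size $p-e+1$ vanish, because $I^+=I$. So the two images coincide. Thus $g^{-1}W$ belongs formally to $\E N_0$ on $V\setminus\Sigma$, and, as before, at all other points. By (M2) and (M3), $g^{-1}N=\E N_0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lin}}

We work near a point $0$ with $\wh P\neq0$. Let $d$ be the Krull dimension of $\wh P$, and let $l$ be the sum of its lengths at the primes of dimension $d$. We argue by lexicographic induction on $(d,l)$, for all modules and points at once. Invariance refers to the structure generated by the $\dz j$.

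Among the finitely generated invariant ideals $I\supset\Phi_0(P)$ with $\dim\wh\E/\wh I=d$, choose one with $\wh I$ maximal. We claim that $P/IP\cong\E\otimes P_0$ in some complex coordinates. For $I=\fm$ this is Lemma~\ref{lem:next}(a).

Otherwise, let $I'$ be given by Lemma~\ref{lem:next}(b) for $(I,P/IP)$. By maximality $\dim\wh\E/\wh I'<d$, so $I'=\fa\E$ is holomorphic by induction. The local dimension of its zero set $\Sigma$ is upper semicontinuous. Hence, on a fixed neighbourhood, every module killed by a power of $\fa$ has dimension less than $d$ at every point. By induction, $\E/I$ and $P/IP$ are holomorphic along $\Sigma$. Proposition~\ref{prop:straight}, with $\mu_j=0$, proves the claim.

So $P/IP$ has a finite resolution which stays exact on Taylor series. By (M4), $IP$ is finitely presented, and $\wh\E\otimes IP$ is the kernel of $\wh P\to\wh P/\wh I\wh P$. The last module has dimension $d$, so $IP$ is zero or has a smaller pair $(d,l)$. By induction it has a finite resolution. By (M4) so does $P$, and Theorem~\ref{thm:pali} applies. \qed

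\subsection{Normal forms to infinite order}

We now return to a singular elliptic structure $\F$ of complex type at $0$.

\begin{lemma}\label{lem:thick}
Suppose that $\fa\E$ is invariant and that $\dz j\in\F+\fa^2\X$ for all $j$. Then, after a change of coordinates preserving $\fa\E$, the module $\F$ contains vector fields of the form \eqref{eq:Z}.
\end{lemma}

\begin{proof}
Fix a polydisc $U$ on which the hypotheses hold, and work with germs along $\Sigma\cap U$. Suppose that $\F$ contains fields $Z_j=\dz j+\mu_j$ with $\mu_j\in\fa^k\X'$, where $k\ge2$. For $k=2$ this follows from the hypothesis by taking linear combinations.

The module $N=\F\cap\X'$ is a complement in $\F$ to the span of the $Z_j$, so it is locally finitely generated. It is preserved by $[Z_j,\cdot\,]$ and contains $[Z_i,Z_j]$. Since $N$ preserves $\fa\E$, we have $[\mu_j,N]\subset\fa^k\X'$. So $N+\fa^k\X'$ is preserved by the $\dz j$, and it is holomorphic by Theorem~\ref{thm:lin}. By (M4), the module
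\[
P=(N+\fa^k\X')/(N+\fa^{k+1}\X')
\]
is locally finitely presented.

On $\fa^k\X'$, the operator $[Z_j,\cdot\,]$ agrees with $\dz j$ modulo $\fa^{2k-1}\X'\subset\fa^{k+1}\X'$. These operators therefore induce a flat $\db$-connection on $P$, which is $\db$-coherent by Theorem~\ref{thm:lin}. The $P$-valued form $\sum\mu_j\,d\bar z_j$ is closed, because $[Z_i,Z_j]\in N$. By Cartan's Theorem B it is exact on all of $U$. After subtracting elements of $N$ from the $Z_j$, we may thus assume that
\[
\mu_j\equiv\dz jv\mod\fa^{k+1}\X',\qquad v\in\fa^k\X'.
\]

Put $z'=z-v$. Then $Z_jz'\in\fa^{k+1}\E$. The map $z'$ agrees with the identity to first order on $\Sigma\cap U$. So it is a germ of diffeomorphism along that set, and it preserves $\fa\E$ by Nakayama's lemma. In the coordinates $z'$, suitable combinations of the $Z_j$ satisfy our assumption with $k+1$ in place of $k$, along the same set $\Sigma\cap U$.

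Borel summation of the successive corrections gives coordinates in which the assumption holds for every $k$. In these coordinates, $N+\fa^k\X'$ is holomorphic for all $k$, as above. Fix any $Z_j=\dz j+\mu_j$ in $\F$ with $\mu_j\in\X'$. Then $\mu_j\in N+\fa^k\X'$ for all $k$. By Lemma~\ref{lem:closure}, subtracting an element of $N$ makes $\mu_j$ flat.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

By Section~\ref{sub:type}, we may assume that $0$ is of complex type. We prove that the theorem holds for $\F+I^2\X$, for every finitely generated invariant ideal $I\subset\fm$. The case $I=0$ is the desired result. Since $\wh\E$ is Noetherian, we may assume the statement for all such ideals $I'$ with $\wh I'\supsetneq\wh I$.

The module $\X/(\F+I^2\X)$ is an extension of
\[
P_1=\X/(\F+I\X)\qquad\text{by}\qquad P_2=(\F+I\X)/(\F+I^2\X).
\]
Both are killed by $I$, and $\F$ acts on them by Lie brackets. By (M4) and Proposition~\ref{prop:res}, it suffices to show that each has a finite resolution. The module $P_1$ is finitely presented, and by (M4) so is $P_2$ once $P_1$ has been treated. If $I=\fm$, we conclude by Lemma~\ref{lem:next}(a).

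Suppose that $I\neq\fm$, and let $P$ be first $P_1$ and then $P_2$. Choose $I'$ for $(I,P)$ by Lemma~\ref{lem:next}(b). By induction there are coordinates with $\dz j\in\F+I'^2\X$. The $\dz j$ then preserve $I'$, so $I'=\fa\E$ by Theorem~\ref{thm:lin}. By Lemma~\ref{lem:thick}, we may assume that $\F$ contains fields $Z_j$ as in \eqref{eq:Z}.

To apply Proposition~\ref{prop:straight}, we need $\E/I$ and $P$ to be holomorphic along $\Sigma$. By Theorem~\ref{thm:lin}, it is enough that the flat vector field $\nu=[Z_i,Z_j]\in\F$ acts by zero on their quotients by $\fa^k$, for all $k$. This is clear for $\E/I$ and $P_1$. So $P_1$ has a finite resolution, and $I$ is holomorphic in some coordinates. In particular, $I$ has the coordinate-independent property (M2).

The module $P_2$ is spanned by the classes of $gY$, with $g\in I$ and $Y\in\X$, and
\[
[\nu,gY]=\nu(g)Y+g[\nu,Y].
\]
The second term lies in $\fa^kI\X$. The function $\nu(g)\in I$ is flat, so $\nu(g)/\delta^k$ is smooth and belongs formally to $I$ at every point. By (M2), $\nu(g)\in\delta^kI\subset\fa^kI$. Hence $\nu$ acts by zero on $P_2/\fa^kP_2$, and Proposition~\ref{prop:straight} gives a finite resolution of $P_2$. \qed

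\appendix

\section{Structures with a finite resolution}

Here we carry Malgrange's gauge-fixing argument \cite{Ma2} over to differential graded algebras. The proof does not use Section~\ref{sec:proofs}.

\begin{proposition}\label{prop:res}
Theorem~\ref{thm:main} holds at a point of complex type if $\X/\F$ has a finite resolution.
\end{proposition}

\begin{proof}
The stalk of $\F$ at $0$ also has a finite resolution. Every free resolution of a Lie--Rinehart algebra in characteristic zero carries a Lie $\infty$-algebroid structure lifting the bracket \cite{LL}; for singular foliations this is due to \cite{LLS}. Dually, we obtain a free graded commutative $\E$-algebra on finitely many generators of positive degree, with a derivation $Q$ of degree one and $Q^2=0$. On functions, $Qg=\sum X_a(g)\zeta^a$, where the $\zeta^a$ are the generators of degree one and the $X_a$ generate $\F$.

Choose complex coordinates with $\F(0)$ spanned by the $\dz j$. Then $Qz_j$ vanishes at $0$, and the elements $\theta^j=Q\bar z_j$ can be completed to free generators by homogeneous elements $\eta^a$. We call $u=(u^A)=(z,\eta)$ a \emph{frame}. It identifies elements of the algebra with functions valued in the fixed graded algebra $\C[\theta,\eta]$. On such functions, put
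\[
d=\sum\theta^j\dz j,\qquad d^*=\sum\partial_{\theta^j}\partial_{z_j},\qquad dd^*+d^*d=\Delta=\sum\partial_{z_j}\dz j .
\]
With $q^A=Qu^A$, we have $Q=d+\sum q^B\partial_{u^B}$. So $Q^2=0$ gives
\begin{equation}\label{eq:MC}
dq^A+\sum_B q^B\partial_{u^B}q^A=0 .
\end{equation}

We look for a frame with $dd^*q=0$. Let $u_v=u+v$, where $v^A$ has the degree of $u^A$ and zero $1$-jet at $0$. Let $q_v$ be the function representing $Qu_v$ in the new frame, and let $d_v,d_v^*$ be the operators defined by the new coordinates. The function $q_v$ and the coefficients of these operators depend smoothly on the point and on the $1$-jet of $v$. Therefore
\begin{equation}\label{eq:harm}
d_v^*q_v+d_v(d^*v)=0
\end{equation}
is a determined quasilinear system of second order for $v$.

We compute its principal part at $0$. First derivatives of $v$ enter $q_v^A$ in two ways. The term $Qv^A$ contributes $dv^A$. The substitution $\theta^j=\theta_v^j-Q\overline{v^{z_j}}$ contributes terms in derivatives of $\overline{v^{z_j}}$, multiplied by $\partial_{\theta^j}q^A(0)$, and these vanish when $u^A$ is one of the coordinates $z$. So the principal part is triangular, with $d^*d+dd^*=\Delta$ on the diagonal.

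Write \eqref{eq:harm} as $a(x,v,\partial v)\partial^2v+b(x,v,\partial v)=0$, and substitute $v(x)=\epsilon y(x/\epsilon)$. On the unit ball the equation becomes
\[
a(\epsilon x,\epsilon y,\partial y)\,\partial^2y+\epsilon\, b(\epsilon x,\epsilon y,\partial y)=0 .
\]
For $\epsilon=0$ it is solved by $y=0$, and its linearization there is the triangular operator above. Solving Poisson equations and subtracting affine functions gives a bounded right inverse from $C^{\alpha}$ to the $C^{2,\alpha}$ functions with zero $1$-jet at $0$. The implicit function theorem yields a solution for small $\epsilon>0$, and it is smooth by Schauder regularity.

Applying $d_v$ to \eqref{eq:harm} shows that the new frame satisfies $dd^*q=0$. Together with \eqref{eq:MC}, this gives
\[
\Delta q^A+d^*\Big(\sum_Bq^B\partial_{u^B}q^A\Big)=0 .
\]
This is a determined polynomial system for the finitely many coefficients of $q$. Its second-order nonlinear terms carry a factor $Qz_j$, which vanishes at $0$, so it is elliptic near $0$. Smooth solutions of analytic elliptic systems are analytic \cite{Mo}. Hence the $Qz_j$ have analytic coefficients. Since $Q\bar z_j=\theta^j$, the module $\F$ has real-analytic generators, and Lemma~\ref{lem:formal} applies.
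\end{proof}

\end{document}
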